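\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[left=3cm,right=3cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{ex}[lemma]{Example}
\theoremstyle{remark}
\newtheorem*{recol}{Recollection}
\newtheorem*{conv}{Convention}

\DeclareMathOperator{\Q}{\mathsf{Qcoh}}
\DeclareMathOperator{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\Mod}{\mathsf{Mod}}
\DeclareMathOperator{\Rep}{\mathsf{Rep}}
\DeclareMathOperator{\Desc}{\mathsf{Desc}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
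\DeclareMathOperator{\HOM}{\underline{Hom}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\TS}{TS}
\DeclareMathOperator{\GL}{GL}
\newcommand{\fp}{\mathrm{fp}}
\newcommand{\Homt}{\Hom_{\mathrm{fc}\otimes/\IK}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\Kbar}{\overline{\IK}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Fh}{\widehat{F}}

\title[Recognition of algebraic stacks]{Finitely presented tensor categories\\ and recognition of algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
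\noindent
Over a field of characteristic zero, we characterize the tensor categories of coherent modules on algebraic stacks of finite type with quasi-affine diagonal. They are the finitely presented, noetherian, weakly rigid tensor categories in which every object has a vanishing exterior power. Neither a fiber functor nor a supply of dualizable objects is assumed. We also prove that a stack $X$ of finite type with affine stabilizers has quasi-affine diagonal if and only if the tensor powers of one coherent module generate $\Coh(X)$, if and only if $\Coh(X)$ is finitely presented as a tensor category.
\end{abstract}
\maketitle

\section{Introduction}

An algebraic stack can often be recovered from its tensor category of quasi-coherent modules. This is known for quasi-compact quasi-separated schemes \cite{BC14}, for stacks of finite type with affine stabilizers \cite{HR19}, and for quasi-compact stacks with affine diagonal \cite{Lur05,Ste23}. In many cases fiber products become pushouts of tensor categories \cite{Sch18,Bra20,Ste23}, and other geometric constructions are described by universal properties among all tensor categories \cite{Bra14}. So a large part of algebraic geometry embeds into the theory of tensor categories. The \emph{recognition problem} asks for an intrinsic description of the image of this embedding.

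Let $\IK$ be a field of characteristic zero. Deligne has solved the problem for gerbes: a rigid abelian tensor category with $\End(\O)=\IK$ is Tannakian if and only if every object has a vanishing exterior power \cite[Th\'eor\`eme 7.1]{Del90}. Sch\"appi has extended this to stacks with the resolution property \cite[Theorem 1.4]{Sch18}. Both proofs build a fiber functor out of the dualizable objects, which are assumed to generate the category. For stacks with affine stabilizers this assumption forces the diagonal to be affine \cite{Tot04,Gro17}, so that it already fails for the plane with a double origin. Sch\"appi points out that no recognition result is available without it \cite[Section 2]{Sch18}, and Hall and Rydh explicitly leave the problem aside \cite[Section 1]{HR19}.

We solve the problem for all stacks of finite type with quasi-affine diagonal. Among the stacks of finite type, these include the algebraic spaces, the Deligne--Mumford stacks with separated diagonal, and the quotients of algebraic spaces by affine algebraic groups. In the statement, an ideal is a subobject of the unit $\O$, and internal hom-objects are formed in $\Ind(\A)$.

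\begin{thm}\label{intro-1}
Let $\A$ be an essentially small abelian $\IK$-linear tensor category with right exact tensor product. Then $\A\simeq\Coh(X)$ for an algebraic stack $X$ of finite type over $\IK$ with quasi-affine diagonal if and only if the following conditions hold.
\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=*]
\item\label{A1} $\A$ is \emph{finitely presented}: tensor functors out of $\A$ commute with directed colimits of finitely cocomplete tensor categories.
\item\label{A2} $\A$ is \emph{noetherian}: the subobjects of each object satisfy the ascending chain condition, and for every ideal $I$ and all $M'\subseteq M$ there is some $n$ with $M'\cap I^nM\subseteq IM'$.
\item\label{A3} $\A$ is \emph{weakly rigid}: we have $\HOM(M,\O/{\Ann M})\neq0$ for $0\neq M\in\A$, and
\[\theta: M\otimes\HOM(N,E)\to\HOM\bigl(\HOM(M,N),E\bigr),\quad m\otimes\varphi\mapsto\bigl(f\mapsto\varphi(f(m))\bigr)\]
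is an isomorphism for all $M,N\in\A$ and all injective objects $E\in\Ind(\A)$.
\item\label{A4} Every $M\in\A$ has \emph{finite rank}: $\Lambda^nM=0$ for some $n$.
\end{enumerate}
In this case $X$ is the stack of right exact tensor functors $\A\to\Mod_\fp(B)$.
\end{thm}

Together with \cite[Theorem 1.1]{HR19} this gives an anti-equivalence between the $2$-category of these stacks and the $2$-category of these tensor categories, with invertible $2$-morphisms. Condition \ref{A1} holds for every tensor category given by finitely many objects, morphisms and relations. The second half of \ref{A2} is the Artin--Rees lemma; we do not know whether it follows from the other conditions. The morphism $\theta$ is invertible whenever $M$ is dualizable, and for modules over a noetherian ring its invertibility goes back to \cite[Proposition VI.5.3]{CE56}. None of the conditions mentions an atlas or the diagonal.

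Both directions of the theorem require work. The necessity of \ref{A1} is part of our second result, which also explains where the condition on the diagonal comes from.

\begin{thm}\label{intro-2}
For an algebraic stack $X$ of finite type over $\IK$ with affine stabilizers the following are equivalent.
\begin{enumerate}[leftmargin=*]
\item The diagonal of $X$ is quasi-affine.
\item There is some $G\in\Coh(X)$ such that every coherent module is a quotient of a direct sum of tensor powers of $G$.
\item The tensor category $\Coh(X)$ is finitely presented.
\end{enumerate}
\end{thm}

By the theorem of Totaro and Gross \cite{Tot04,Gro17}, one can choose $G$ locally free exactly when $X$ is a quotient of a quasi-affine scheme by some $\GL_n$. For schemes, (2) was known, see \cite{Gro17} and \cite[Corollary 4.3]{Bra20}, and Brandenburg has shown how to obtain universal properties of $\Q(X)$ from open coverings \cite[Section 7]{Bra20}. We use his localizations at idals throughout. The new ingredient in the proof of (3) consists of two kinds of coverings of tensor categories for which descent of morphisms follows from finitely many identities.

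For the sufficiency in Theorem \ref{intro-1} we cannot trivialize vector bundles as in \cite{Del90,Sch18}, since there may be too few of them. Instead, we apply Deligne's theorem at a single prime ideal and deform the resulting fiber functor.

\begin{thm}\label{intro-3}
Assume that $\A$ satisfies \ref{A2}--\ref{A4} and is generated by the tensor powers of one object. For every prime ideal $\p\subseteq\O$ there are a complete noetherian local ring $R$ and an exact tensor functor $\A\to\Mod_\fp(R)$ which maps $\p$ to the maximal ideal and preserves internal hom-objects.
\end{thm}

These formal charts are then algebraized by Artin's method \cite{Art74}. Gluing of tensor functors along nilpotent thickenings is not formal, because their values need not be flat, so we do not invoke Artin's criterion as it stands. We prove that exactness of a tensor functor is an open condition, and that infinitely many deformations of an exact tensor functor can be combined into one. The idea of deducing openness of versality from infinite products is due to Hall \cite{Hal17} and Bhatt \cite[Tag 0CXR]{Stacks}. The use of strata and their infinitesimal neighborhoods is inspired by \cite{HR19}.

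Section \ref{sec:covers} contains preliminaries. Theorem \ref{intro-2} is proven in Sections \ref{sec:gen} and \ref{sec:fp}. Section \ref{sec:rigid} draws the first consequences of weak rigidity, and Section \ref{sec:charts} proves Theorem \ref{intro-3}. Section \ref{sec:flat} treats flatness. The stack $X$ is shown to be algebraic in Section \ref{sec:alg}, and its coherent modules are identified in Section \ref{sec:rec}.

\tableofcontents

\section{Covers and quasi-affine extensions}\label{sec:covers}

\begin{conv}
We fix a field $\IK$ of characteristic zero. Rings are commutative $\IK$-algebras. Algebraic stacks are those of \cite{Stacks}, and a stack of finite type is understood to be quasi-separated. A \emph{small tensor category} is an essentially small, finitely cocomplete, $\IK$-linear symmetric monoidal category whose tensor product is linear and right exact in each variable. It need not be abelian. \emph{Tensor functors} are linear, right exact and strong symmetric monoidal; they form categories $\Homt(\D,\E)$. We extend them to ind-objects without changing the notation. Algebras are commutative. Directed colimits of small tensor categories are formed on the underlying categories.
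\end{conv}

\begin{defi}
A small tensor category $\A$ is \emph{finitely presented} if
\[{\varinjlim}_i\Homt(\A,\D_i)\to\Homt(\A,{\varinjlim}_i\D_i)\]
is an equivalence for every directed system of small tensor categories $\D_i$. If $\A$ is abelian, we call $G\in\A$ a \emph{tensor generator} if every object is a quotient of a finite direct sum of objects $G^{\otimes n}$, $n\geq0$. An object $M$ has \emph{rank at most $r$} if $\Lambda^{r+1}M=0$.
\end{defi}

\begin{lemma}\label{fp-gen}
A finitely presented abelian tensor category $\A$ has a tensor generator.
\end{lemma}

\begin{proof}
For a finite set $S$ of objects, the quotients of finite sums of tensor products of objects in $S$ form a full subcategory $\A_S$ closed under tensor products and finite colimits. The identity of $\A=\varinjlim_S\A_S$ factors through some $\A_S$ up to isomorphism. The direct sum of the objects in $S$ is then a tensor generator.
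\end{proof}

The next lemma is well known.

\begin{lemma}\label{schur}
Let $P,N$ be objects of rank at most $r$ in a small tensor category $\D$, and let $V,V'$ be vector spaces of dimension $r$.
\begin{enumerate}[leftmargin=*]
\item There is a tensor functor $T$ from the finite-dimensional polynomial representations of $\GL(V)\times\GL(V')$ to $\D$ with $T(V)=P$ and $T(V')=N$. In particular, the symmetry of $\Lambda^rP\otimes\Lambda^rP$ is the identity.
\item If $\Lambda^rP$ is invertible, there is a tensor functor $\Rep(\GL(V))\to\D$ with $V\mapsto P$. In particular, $P$ is dualizable.
\end{enumerate}
\end{lemma}

\begin{proof}
By Schur--Weyl duality there are no non-zero morphisms between the representations $V^{\otimes m}\otimes V'^{\otimes n}$ for different $(m,n)$, and their endomorphism algebras are the quotients of $\IK[\Sigma_m\times\Sigma_n]$ by the ideals generated by the antisymmetrizers on $r+1$ letters. This defines $T$ on these objects, and then on summands of their finite sums. It is right exact since its domain is semisimple. For (2), notice that $\Rep(\GL(V))$ arises from the polynomial representations by inverting $\Lambda^rV$.
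\end{proof}

\begin{recol}
An \emph{idal} is a morphism $e:J\to\O$ with $e\otimes J=J\otimes e$; ideals are examples. An idal which is a regular epimorphism is invertible \cite[Lemma 3.1]{Bra20}. Any $e:Q\to\O$ factors through a universal idal, the coequalizer of $e\otimes Q$ and $Q\otimes e$ \cite[Lemma 2.6]{Bra20}. If $J$ is a finitely presentable idal in a locally finitely presentable tensor category $\C$, then the localization $\C_J$ which inverts $J\to\O$ is again locally finitely presentable. It is a reflective subcategory of $\C$ with reflector
\begin{equation}\label{deligne}
M\mapsto{\varinjlim}_n\HOM(J^{\otimes n},M),
\end{equation}
see \cite[Theorem 5.3]{Bra20}. If $\C=\Q(X)$ for a stack $X$ of finite type and $j:X_J\to X$ is the open substack on which $J\to\O$ is invertible, then \eqref{deligne} is $j_*j^*M$, so that $\C_J\simeq\Q(X_J)$. This is Deligne's formula \cite[Corollary 4.2]{Bra20}, which may be checked on an atlas.
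\end{recol}

We call $e:Q\to\O$ a \emph{cover} if its universal idal is invertible, that is, if $e$ is the coequalizer of $e\otimes Q$ and $Q\otimes e$.

\begin{rem}\label{covers}
Tensor functors preserve covers. In an abelian tensor category every epimorphism onto $\O$ is a cover. If a cover factors through $e':Q'\to\O$, then $e'$ is a cover, since its universal idal is a split epimorphism. Finally, if $e,e'$ are covers, then so is $e\otimes e'$. Indeed, let $h:Q\otimes Q'\to L$ coequalize the pair attached to $e\otimes e'$. The identity $h(q,q')e(p)=h(p,q')e(q)$ holds after tensoring with the epimorphism $e\otimes e'$, and hence it holds. Thus $h$ descends in the first variable, and then likewise in the second.
\end{rem}

\begin{defi}
A \emph{quasi-affine datum} in a small tensor category $\D$ is a pair $(A,u)$ consisting of an algebra $A\in\Ind(\D)$ and a morphism $u:P\to A$ with $P\in\D$. Let $J$ be the universal idal of $P\otimes A\to A$ in $\Mod(A)$. The \emph{quasi-affine extension} $\D[A,u]$ is the category of finitely presentable objects of $\Mod(A)_J$. We write $u^n:P^{\otimes n}\to A$ for the $n$-fold product of $u$.
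\end{defi}

\begin{rem}\label{qaff}
We will use the following properties.
\begin{enumerate}[leftmargin=*]
\item\label{qaff-univ} By \cite[Proposition 5.3.1]{Bra14} and the universal property of the localization, a tensor functor $\D[A,u]\to\E$ amounts to a tensor functor $F:\D\to\E$ and an algebra morphism $\varphi:F(A)\to\O$ such that $\varphi\circ F(u)$ is a cover. Hence $\E[F(A),F(u)]$ is the pushout of $\D[A,u]$ along $F$, and its formation commutes with directed colimits in $\E$.
\item\label{qaff-frac} Let $L',L\in\D$. A morphism $t:L'\to A\otimes L$ induces a morphism $L'\to L$ in $\D[A,u]$. By \eqref{deligne}, the latter vanishes if and only if $u^nt:P^{\otimes n}\otimes L'\to A\otimes L$ vanishes for some $n$. Moreover, for every $s:L'\to L$ in $\D[A,u]$, some $u^ns:P^{\otimes n}\otimes L'\to L$ is induced in this way.
\item Let $\D=\Coh(X)$ for a stack $X$ of finite type, and let $A$ be an algebra of finite type. Then $\D[A,u]\simeq\Coh(X[A,u])$, where $X[A,u]\subseteq\Spec_X(A)$ is the open substack on which $u$ generates the unit ideal. Every open substack has this form.
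\end{enumerate}
\end{rem}

\section{Tensor generators}\label{sec:gen}

In this section we prove the equivalence of (1) and (2) in Theorem \ref{intro-2}. We pass from a stack to a scheme in two steps. Notice that the covering in (2) below is usually not flat.

\begin{lemma}\label{twosteps}
Let $X$ be a stack of finite type with quasi-affine diagonal.
\begin{enumerate}[leftmargin=*]
\item If $X$ is Deligne--Mumford, there are a coherent algebra $A$ and an ideal $u:P\hookrightarrow A$ such that $X[A,u]$ is an affine scheme and $X[A,u]\to X$ has sections \'etale locally.
\item In general, there is a datum $(A,u)$ with $A=\Sym(M)$, $M\in\Coh(X)$, such that $X[A,u]$ is Deligne--Mumford and $X[A,u]\to X$ has sections smooth locally.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Apply Zariski's main theorem \cite[Th\'eor\`eme 16.5]{LMB00} to an affine \'etale atlas.

2. Let $p:U\to X$ be a smooth atlas with $U$ affine. Then $U\times_XU$ is quasi-affine of finite type, so finitely many of its functions define an immersion into an affine space over $U$. They are sections of $p^*p_*\O_U$, and hence of $p^*M$ for some coherent $M\subseteq p_*\O_U$. The induced morphism $U\to\Spec_X(\Sym M)$ is an immersion, as we see after base change along $p$. Its image therefore consists of points with trivial stabilizer. Let $X[A,u]$ be the open substack of points with unramified stabilizer.
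\end{proof}

Let $\TS^j(N)\subseteq N^{\otimes j}$ denote the direct summand of symmetric tensors. A pairing $M\otimes N\to\O$ induces, degree by degree, pairings
\[\langle-,-\rangle:\Sym(M)\otimes\TS^{\leq d}(N)\to\O.\]
For a section $\varphi$ of $N$, pairing with $\sum_{j\leq d}\varphi^{\otimes j}$ evaluates the polynomials in $\Sym^{\leq d}(M)$ at $\varphi$.

\begin{prop}\label{gen-exists}
If $X$ is of finite type with quasi-affine diagonal, then $\Coh(X)$ has a tensor generator.
\end{prop}

\begin{proof}
First let $X$ be Deligne--Mumford, and choose $P\subseteq A$ as in Lemma \ref{twosteps}(1). Let $L\in\Coh(X)$. The $A$-module $L^!\coloneqq\HOM(A,L)$ is globally generated on the affine scheme $X[A,u]$. By Deligne's formula there is an $A$-linear map $h:(P^{\otimes_An})^{\oplus s}\to L^!$, with $n\geq1$, which is surjective on $X[A,u]$. Its image contains $P^cL^!$ for some $c$. \'Etale locally on $X$ there are an algebra morphism $\lambda:A\to\O$ and a section $a$ of $P$ with $\lambda(a)=1$. For a local section $l$ of $L$, the section $\lambda(-)l$ of $L^!$ is fixed by $a^c$, so it lies in the image of $h$, and its value at $1$ is $l$. Hence $h$ followed by evaluation at $1$ is an epimorphism onto $L$. Thus $P$ is a tensor generator.

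In general, choose $(A,u)$ as in Lemma \ref{twosteps}(2) and put $N\coloneqq\HOM(M,\O)$. By the first case $X[A,u]$ has a tensor generator. Since $\pi:X[A,u]\to X$ is quasi-affine, we may take it of the form $\pi^*G_1$. Given $L\in\Coh(X)$, choose an epimorphism $s:\pi^*L'\to\pi^*L$, where $L'$ is a finite sum of tensor powers of $G_1$. By Remark \ref{qaff}(\ref{qaff-frac}) some epimorphism $u^ns$ is induced by a morphism $P^{\otimes n}\otimes L'\to\Sym^{\leq d}(M)\otimes L$. The pairing turns it into a morphism
\[P^{\otimes n}\otimes L'\otimes\TS^{\leq d}(N)\to L.\]
This is an epimorphism. In fact, a smooth local section of $\pi$ is a local section $\varphi$ of $N$, and inserting $\sum_{j\leq d}\varphi^{\otimes j}$ gives the pullback of $u^ns$ along this section. Hence $P\oplus G_1\oplus N$ is a tensor generator.
\end{proof}

\begin{prop}\label{gen-qaff}
Let $X$ be of finite type with affine stabilizers. If $\Coh(X)$ has a tensor generator $G$, then $X$ has quasi-affine diagonal.
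\end{prop}

\begin{proof}
Let $p:U=\Spec(B)\to X$ be a smooth atlas. Generators $\varphi_1,\dotsc,\varphi_s$ of $\Hom_B(p^*G,B)$ define a morphism $\sigma:U\to Y\coloneqq\Spec_X(\Sym(G^{\oplus s}))$. Let $v\in U$ be a closed point with residue field $\kappa$, and let $W\subseteq(G\otimes\kappa)^*$ be the span of the reductions of the $\varphi_i$. The stabilizer $H$ of $\sigma(v)$ is the subgroup of the stabilizer of $p(v)$ which acts trivially on $W$. We claim that $H$ is trivial.

For this we may shrink $X$ and $U$, and so assume that the residual gerbe at $p(v)$ is closed, with ideal $I$. It has affine diagonal, and therefore so have its infinitesimal neighborhoods. Hence $q:\Spec(B/I^nB)\to X$ is affine for all $n$. By the Artin--Rees lemma, applied to the dual of a presentation of $p^*G$, we can choose $n\geq1$ such that every linear map $p^*G\to B/I^nB$ agrees modulo $I$ with a linear map $p^*G\to B$.

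For $L\in\Q(X)$, call a linear form on $L\otimes\kappa$ \emph{liftable} if it is the reduction of a map $p^*L\to B/I^nB$. The liftable forms for $G$ are the elements of $W$. Fixing all variables but one, we see that the liftable forms for $G^{\otimes m}$ lie in $W^{\otimes m}$. Every $L$ is a quotient of a direct sum of such powers, so $H$ fixes all liftable forms. Now take $L=q_*\O$. Then $L\otimes\kappa$ is the coordinate ring of the affine scheme $\Spec(B/I^nB)\times_X\Spec(\kappa)$, on which $H$ acts freely. Evaluation at the rational point given by $v$ is liftable, because it is the reduction of the counit $p^*L=q^*q_*\O\to\O$. So $H$ fixes this point, which proves the claim.

The pullback of the inertia of $Y$ to $U$ is a group space of finite type with trivial closed fibers, and hence it is trivial. Consider the affine scheme $U'\coloneqq Y\times_XU$. It follows that $U\times_XU=U\times_YU'\to U\times U'$ is a monomorphism of finite type, and thus quasi-affine by Zariski's main theorem. Hence $U\times_XU$ is a quasi-affine scheme.
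\end{proof}

\section{Finite presentation}\label{sec:fp}

To spread out a tensor functor on $\Coh(X)$ we have to descend along the coverings of Lemma \ref{twosteps} inside tensor categories which are not abelian and in which only finitely many identities are known. The following definition isolates these identities.

\begin{defi}\label{types}
Let $(A,u:P\to A)$ be a quasi-affine datum in a small tensor category $\D$.
\begin{enumerate}[leftmargin=*]
\item It is of \emph{type I} if $A=\Sym(M)$ with $M\in\D$, the morphism $u$ factors through $\Sym^{\leq d}(M)$, and there is a pairing $M\otimes N\to\O$ in $\D$ such that $P,N$ have finite rank and $\langle u,-\rangle:P\otimes\TS^{\leq d}(N)\to\O$ is a cover.
\item It is of \emph{type II} if $A\in\D$ and there are a pairing $b:A\otimes N\to\O$ in $\D$ and a number $r$ such that $A,P,N$ have rank at most $r$ and $b(u^r,-):P^{\otimes r}\otimes N\to\O$ is a cover.
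\end{enumerate}
\end{defi}

Each type involves finitely many objects, morphisms and identities. So it is preserved by tensor functors, and a datum of either type in $\varinjlim_i\D_i$ comes from one of the same type in some $\D_i$. The data in Lemma \ref{twosteps}(2) and (1) are of type I and II, with $N=\HOM(M,\O)$ and $N=\HOM(A,\O)$ respectively: the local sections show that the required morphisms are epimorphisms.

\begin{lemma}\label{gauss}
Let $(A,u)$ be of type I or II. For every $n\geq1$ there are an object $N_n\in\D$ and a pairing $b_n:A\otimes N_n\to\O$ such that $b_n(u^n,-):P^{\otimes n}\otimes N_n\to\O$ is a cover.
\end{lemma}

\begin{proof}
Choose $T$ as in Lemma \ref{schur}(1). Let $\Omega$ be a direct sum of polynomial representations. A morphism $T(\Omega)\to\O$ extends to an algebra morphism $T(\Sym\Omega)\to\O$. Let $\mathfrak{a}\subseteq\Sym\Omega$ be an invariant ideal such that $T(\mathfrak{a})\to\O$ vanishes, and let $E_1\to\Sym\Omega\leftarrow E_2$ be equivariant maps from finite-dimensional polynomial representations. We will use the following principle.
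\begin{itemize}[leftmargin=2em]
\item[$(*)$] If $E_1$ maps into the radical of $(E_2)+\mathfrak{a}$ and $T(E_1)\to\O$ is a cover, then $T(E_2)\to\O$ is a cover.
\end{itemize}
Indeed, by semisimplicity some product map $E_1^{\otimes k}\to\Sym\Omega$ lifts to $(E_2\otimes\Sym\Omega)\oplus\mathfrak{a}$. Hence the cover $T(E_1)^{\otimes k}\to\O$ factors through $T(E_2)\to\O$, and Remark \ref{covers} applies. The condition on radicals can be tested on points with values in extension fields of $\IK$.

For type I we take $\Omega=E_1=V\otimes\TS^{\leq d}(V')$, $\mathfrak{a}=0$, $N_n=\TS^{\leq nd}(N)$ and $b_n=\langle-,-\rangle$. The product of $\Sym(M)$ is adjoint to the deconcatenation of symmetric tensors. Therefore $b_n(u^n,-)$ comes from the map
\[E_2\coloneqq V^{\otimes n}\otimes\TS^{\leq nd}(V')\to\Sym^n(\Omega)\]
given by deconcatenation. A point of $\Spec(\Sym\Omega)$ is a linear map from $V$ to the polynomials of degree at most $d$ on $V'$. It kills $E_2$ if and only if all $n$-fold products of these polynomials vanish. Then the polynomials vanish, so $(*)$ applies.

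For type II we take $\Omega=\Sym(V)\otimes V'$ with the morphism $\Sym(P)\otimes N\to A\otimes N\to\O$. Let $\mathfrak{a}$ be generated by the minors of size $r+1$ of the multiplication pairing $\Sym(V)\otimes\Omega\to\Omega$. The corresponding pairing $\Sym(P)\otimes T(\Omega)\to\O$ factors through $A\otimes T(\Omega)$, and $\Lambda^{r+1}A=0$. So $T(\mathfrak{a})\to\O$ vanishes. After extending scalars, a point which kills $\mathfrak{a}$ is a linear form $\lambda$ on $\Omega$ for which the ideal $\mathfrak{b}=\{f\in\Sym(V):\lambda(f\,\Omega)=0\}$ has codimension at most $r$. If $\lambda$ kills $\Sym^{\geq n}(V)\otimes V'$, then $V$ generates a nilpotent ideal of $\Sym(V)/\mathfrak{b}$. Its $r$-th power is zero, so $\lambda$ kills $E_1\coloneqq V^{\otimes r}\otimes V'$. Since $E_1$ is finite-dimensional, $(*)$ applies to $E_2\coloneqq\bigoplus_{j\leq k}V^{\otimes(n+j)}\otimes V'$ for large $k$. We take $N_n=\bigoplus_{j\leq k}P^{\otimes j}\otimes N$ and let $b_n$ be $a\mapsto b(au^j,-)$ on the $j$-th summand.
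\end{proof}

Given $(A,u)$, we put $\D^j\coloneqq\D[A^{\otimes(j+1)},u^{\otimes(j+1)}]$ for $j=0,1,2$. These categories are connected by the usual coface functors, and their descent data form a small tensor category $\Desc(\D^\bullet)$.

\begin{prop}\label{descent}
If $(A,u)$ is of type I or II, then $\D\to\Desc(\D^\bullet)$ is fully faithful.
\end{prop}

\begin{proof}
Write $e_n:Q_n\to\O$ for the cover $b_n(u^n,-)$. If $f:L'\to L$ vanishes in $\D^0$, then $u^n\otimes f=0$ for some $n\geq1$. Applying $b_n$ gives $e_n\otimes f=0$, and hence $f=0$.

Let $s:L'\to L$ be a morphism in $\D^0$ whose two images in $\D^1$ agree. Choose $t:P^{\otimes n}\otimes L'\to A\otimes L$ inducing $u^ns$, with $n\geq1$. The two morphisms
\[t\otimes u^n,\ u^n\otimes t:P^{\otimes n}\otimes P^{\otimes n}\otimes L'\to A\otimes A\otimes L\]
agree in $\D^1$; we suppress the symmetries. After replacing $t$ by $u^mt$ and $n$ by $n+m$ they are equal. Let $\bar t:Q_n\otimes L'\to L$ be obtained from $t$ by applying $b_n$. If we apply $b_n$ to both factors $A$, we get $\bar t\otimes e_n=e_n\otimes\bar t$. Since $e_n$ is a cover, $\bar t=e_n\otimes f$ for some $f:L'\to L$ in $\D$. If we apply $b_n$ only to the second factor, we get $t\otimes e_n=u^n\otimes e_n\otimes f$. Hence $t=u^n\otimes f$. Since $u^n$ is a cover in $\D^0$, we conclude that $s=f$.
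\end{proof}

\begin{lemma}\label{fp-descends}
Let $\A$ be a small abelian tensor category with a tensor generator $G$ and a datum of type I or II. If $\A^0,\A^1,\A^2$ are finitely presented, then so is $\A$.
\end{lemma}

\begin{proof}
Let $F:\A\to\D=\varinjlim_i\D_i$ be a tensor functor. The image of the datum comes from a datum of the same type in $\D_i$ for large $i$, and $\D^\bullet=\varinjlim_i\D_i^\bullet$. The induced morphism $\A^\bullet\to\D^\bullet$ consists of three tensor functors, an isomorphism for each coface, and finitely many identities between these isomorphisms. By assumption it factors through some $\D_i^\bullet$. This gives a tensor functor
\[F_i:\A\to\Desc(\A^\bullet)\to\Desc(\D_i^\bullet).\]
By Proposition \ref{descent} we may regard $\D_i$ as a replete full subcategory of $\Desc(\D_i^\bullet)$, closed under tensor products and finite colimits. In $\Desc(\D^\bullet)=\varinjlim_i\Desc(\D_i^\bullet)$ the object $F_i(G)$ becomes isomorphic to $F(G)$. So it lies in $\D_i$ for large $i$. Every object of $\A$ is the cokernel of a morphism between sums of tensor powers of $G$, so $F_i$ takes values in $\D_i$. It induces $F$, because $\D\to\Desc(\D^\bullet)$ is fully faithful. This proves essential surjectivity, for every directed system.

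Faithfulness holds because a morphism of tensor functors is determined by its component at $G$. For fullness, let $F_i,F_i':\A\to\D_i$ induce $F_j,F_j'$ for $j\geq i$ and $F,F'$ in the colimit. The pairs $(M\in\A,\,F_jM\to F_j'M)$ form a small tensor category $\E_j$. A morphism $F\to F'$ defines a tensor functor $\A\to\varinjlim_j\E_j$ which is a section of the forgetful functor. By what we have shown it factors through some $\E_j$ up to isomorphism. This provides a morphism $F_j\to F_j'$ inducing the given one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-2}]
We have (3)$\Rightarrow$(2) by Lemma \ref{fp-gen} and (2)$\Rightarrow$(1) by Proposition \ref{gen-qaff}. Assume (1). If $X$ is a quasi-affine scheme, write it as $\bigcup_{j=1}^nD(f_j)\subseteq\Spec(B)$ with $B$ of finite type. By Remark \ref{qaff}(\ref{qaff-univ}), tensor functors $\Coh(X)\to\D$ correspond to homomorphisms $B\to\End(\O)$ for which $(f_j):\O^n\to\O$ is a cover. So (3) holds in this case. Now we apply Lemma \ref{fp-descends} twice, using Proposition \ref{gen-exists}. For the datum of Lemma \ref{twosteps}(1) the fiber powers of $X[A,u]$ over $X$ are quasi-affine schemes, which gives (3) for Deligne--Mumford stacks. For the datum of Lemma \ref{twosteps}(2) they are Deligne--Mumford stacks with quasi-affine diagonal, which gives (3) in general.
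\end{proof}

\section{Weak rigidity}\label{sec:rigid}

We first complete the proof that the conditions of Theorem \ref{intro-1} are necessary. Injective modules are handled in a similar way in \cite[Appendix C]{HNR19}.

\begin{rem}\label{inj-stack}
Let $p:\Spec(B)\to X$ be a smooth atlas of a stack of finite type. The unit $L\to p_*p^*L$ is a monomorphism, and $p_*$ preserves filtered colimits. Hence every injective object of $\Q(X)$ is a summand of a direct sum of objects $p_*E_w$, where $E_w$ is the injective hull of the residue field at a prime $w\subseteq B$. Notice that $E_w$ is a directed union of modules over the artinian rings $B_w/w^nB_w$.
\end{rem}

\begin{prop}\label{necessary}
If $X$ is of finite type with quasi-affine diagonal, then $\Coh(X)$ satisfies \ref{A1}--\ref{A4}.
\end{prop}

\begin{proof}
We have just proven \ref{A1}. Conditions \ref{A2}, \ref{A4} and the first half of \ref{A3} can be checked on an atlas, where they are standard. For the second half we may assume $E=p_*E_w$. Let $Q\coloneqq\Hom_B(p^*N,E_w)$. Then $\theta$ is the composition
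\[M\otimes p_*Q\to p_*(p^*M\otimes Q)\to p_*\Hom_B\bigl(\Hom_B(p^*M,p^*N),E_w\bigr).\]
The second map is invertible by \cite[Proposition VI.5.3]{CE56}. A morphism from the spectrum of a field to $X$ is affine \cite[Section 4]{HR19}, and hence the same holds for artinian local rings. Since $Q$ is a directed union of modules over such rings, the first map is invertible by the projection formula for affine morphisms.
\end{proof}

\begin{conv}
From now on $\A$ is a small abelian tensor category which satisfies \ref{A2}--\ref{A4} and has a tensor generator $G$. Then $\C\coloneqq\Ind(\A)$ is a locally noetherian Grothendieck category whose noetherian objects form $\A$. In diagram chases, an element of $M$ is a morphism from a noetherian object to $M$, and we allow ourselves to precompose it with epimorphisms.
\end{conv}

For an ideal $I$ we write $IM$ for the image of $I\otimes M\to M$ and $M[I]\coloneqq\HOM(\O/I,M)$. The objects killed by $I$ form a tensor category $\A/I$, and $\Ann M$ is the largest ideal killing $M$. A proper ideal $\p$ is \emph{prime} if $IJ\subseteq\p$ implies $I\subseteq\p$ or $J\subseteq\p$. As for rings, the primes form a noetherian space with closed subsets $V(I)$, each of which is a finite union of subsets $V(\p)$.

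The kernel and cokernel of $J\otimes M\to M$ are killed by the ideal $J$. Conversely, if $J$ kills the kernel and cokernel of $f:M\to M'$, there is a morphism $J^{\otimes2}\otimes M'\to M$ whose compositions with $f$ are the multiplication maps. Therefore $\C_J=\Ind(\A_J)$, where $\A_J$ is the Serre quotient of $\A$ by the objects killed by a power of $J$.

\begin{defi}
For a prime $\p$ let $\A_\p\coloneqq\varinjlim_{J\not\subseteq\p}\A_J$. This is the Serre quotient of $\A$ by the objects $M$ with $\Ann M\not\subseteq\p$. We put $\A_{\p,n}\coloneqq\A_\p/\p^{n+1}$ and call $\A_{\p,0}$ the \emph{residue category} at $\p$.
\end{defi}

For the rest of this section and in the next one we fix $\p$ and write $\A_n\coloneqq\A_{\p,n}$ and $\C_n\coloneqq\Ind(\A_n)$. The tensor functor $i^*:\C\to\C_n$ has a fully faithful right adjoint $i_*$. We denote the unit of $\C_n$ by $\O$ and the image of $\p$ in it by $\m$.

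\begin{prop}\label{residue}
There are an algebraic gerbe $X_0$ of finite type over the field $k\coloneqq\End_{\A_0}(\O)$ with $\A_0\simeq\Coh(X_0)$, a finite extension $K/k$, and a smooth affine surjection $x:\Spec(K)\to X_0$.
\end{prop}

\begin{proof}
The unit of $\A_0$ is simple by construction. Let $0\neq M\in\A_0$, and let $L=\Lambda^rM$ be its last non-zero exterior power. It is the image of an object of $\A$ with annihilator $\p$. By \ref{A3} this object has a non-zero pairing with values in $\O/\p$. Hence the evaluation $L\otimes L^\vee\to\O$ is an epimorphism in $\C_0$, where $L^\vee\coloneqq\HOM(L,\O)$. The symmetry of $L\otimes L$ is the identity by Lemma \ref{schur}(1). This implies $\varphi\cdot\varphi'(l)=\varphi'\cdot\varphi(l)$ in $L^\vee$, and then
\[(l\otimes\varphi)\,\varphi'(l')=(l'\otimes\varphi)\,\varphi'(l)=(l'\otimes\varphi')\,\varphi(l).\]
So the evaluation is an idal and an epimorphism, and hence invertible. By Lemma \ref{schur}(2), $M$ is dualizable.

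Now $\A_0$ is Tannakian by \cite[Th\'eor\`eme 7.1]{Del90}. Since it has a tensor generator, its gerbe of fiber functors is of finite type and has a point over a finite extension \cite[Th\'eor\`eme 1.12, Corollaire 6.20]{Del90}. This point is smooth because the characteristic is zero.
\end{proof}

In particular, the tensor product of $\C_0$ is exact, and the objects of $\A_n$ have finite length. The following lemma is our substitute for flat resolutions.

\begin{lemma}\label{efface}
Let $M'\subseteq M$ in $\A_n$ and $N\in\C_n$. There is an epimorphism $P\to N$ in $\C_n$ such that the kernel of $P\otimes M'\to P\otimes M$ maps to zero in $N\otimes M'$.
\end{lemma}

\begin{proof}
Embed $N\otimes M'$ into an injective object $E$ of $\C_n$ and put $D\coloneqq\HOM(-,E)$. It suffices to show that $D(M)\to D(M')$ is an epimorphism. For then $P\coloneqq N\times_{D(M')}D(M)$ maps onto $N$, and $P\otimes M'\to N\otimes M'\subseteq E$ extends to $P\otimes M$.

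Assume first that $M'$ is simple. The object $i_*E$ is injective among the objects of $\C$ killed by $\p^{n+1}$. So it equals $\tilde E[\p^{n+1}]$, where $\tilde E$ is its injective hull in $\C$. For every $L\in\C$ killed by $\p^{n+1}$ we get $\HOM(L,\tilde E)=i_*D(i^*L)$. Choose a noetherian $\tilde M\subseteq i_*M$ with $i^*\tilde M=M$. By \ref{A3} for the pair $(\O/\p,\tilde M)$, the restriction $\HOM(\tilde M,\tilde E)\to\HOM(\tilde M[\p],\tilde E)$ is an epimorphism. Hence so is $D(M)\to D(S)$ for $S\coloneqq i^*(\tilde M[\p])\in\A_0$. We have $M'\subseteq S$, since $\p$ kills $\tilde M\cap i_*M'$. On $\A_0$ the functor $D=(-)^\vee\otimes E[\m]$ is exact. This settles the simple case.

In general, choose a simple $S\subseteq M'$. Then $D(M)\to D(S)$ is an epimorphism, and so is $D(M/S)\to D(M'/S)$ by induction on the length of $M'$. The claim follows from the left exactness of $D$.
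\end{proof}

\section{Formal charts}\label{sec:charts}

In this section we lift the atlas $x$ from $\C_0$ to all $\C_n$. We call $\Phi\in\C_n$ \emph{flat} if $\Phi\otimes-$ is exact on $\C_n$, and we put $\tau(\Phi)\coloneqq\ker(\m\otimes\Phi\to\Phi)$.

\begin{lemma}\label{localcrit}
If $\tau(\Phi)=0$, then $\Phi$ is flat.
\end{lemma}

\begin{proof}
We first show that $\m M\otimes\Phi\to M\otimes\Phi$ is a monomorphism for $M\in\A_n$. An element $z$ of its kernel comes from an element of $\m\otimes M\otimes\Phi'$ which vanishes in $M\otimes\Phi'$, for some noetherian $\Phi'\subseteq\Phi$. Choose $P\to M$ as in Lemma \ref{efface} for the inclusion $\m\Phi'\subseteq\Phi'$, let $P'$ be its kernel, and lift our element to $\tilde z\in\m\otimes P\otimes\Phi'$.

The image of $\tilde z$ in $P\otimes\Phi'$ comes from some $y\in P'\otimes\Phi'$, and $y$ vanishes in $(P/\m P)\otimes\Phi'$. Since the tensor product of $\C_0$ is exact, $y$ comes from $(P'\cap\m P)\otimes\Phi'$. Hence it comes from an element of $\ker(\m\otimes P\to M)\otimes\Phi'$. Subtracting this element from $\tilde z$ does not change $z$, so we may assume that $\tilde z$ vanishes in $P\otimes\Phi'$. By the choice of $P$ it then vanishes in $M\otimes\m\Phi'$, and hence in $M\otimes\m\Phi=M\otimes\m\otimes\Phi$. Thus $z=0$.

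Now let $\m M\subseteq M'\subseteq M$. By exactness in $\C_0$ again, the kernel of $M'\otimes\Phi\to M\otimes\Phi$ lies in the image of $\m M\otimes\Phi$, so it is zero. Every monomorphism in $\A_n$ is a composition of such inclusions, and every monomorphism in $\C_n$ is a filtered colimit of monomorphisms in $\A_n$.
\end{proof}

Let $0\to E\to N'\to N\to0$ be exact in $\C_n$ with $\m E=0$. The multiplication $\m\otimes N'\to N'$ factors through $\m\otimes N$ and thus induces a morphism $\tau(N)\to E$, which we call the \emph{invariant} of the extension.

\begin{lemma}\label{ext}
Let $E$ be an injective object of $\C_0$ and $N\in\C_n$. An extension of $N$ by $E$ with invariant zero splits. Every morphism $\tau(N)\to E$ is the invariant of an extension.
\end{lemma}

\begin{proof}
The image of the invariant is $E\cap\m N'$. If it vanishes, then $E\to N'/\m N'$ is a monomorphism in $\C_0$, which splits. For the second claim, Lemma \ref{efface} gives an exact sequence $0\to P'\to P\to N\to0$ such that $\tau(P)\to\tau(N)$ vanishes. By the snake lemma $\tau(N)$ embeds into $P'/\m P'$. We extend the given morphism to $P'/\m P'$ and form the pushout along $P'\to E$.
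\end{proof}

Let $A_0\coloneqq x_*K$. The $A_0$-modules in $\C_0$ are the objects $x_*W$ for $K$-vector spaces $W$. They are injective in $\C_0$, since $x^*$ is exact. The $K$-algebra $H\coloneqq x^*A_0$ is smooth.

\begin{prop}\label{flatalg}
There are flat algebras $A_n\in\C_n$ with $A_n/\m^nA_n\cong A_{n-1}$ for all $n\geq1$.
\end{prop}

\begin{proof}
Assume that $A_{n-1}$ is given. We work in $\C_n$ and put $I\coloneqq\m^n$ and $E\coloneqq I\otimes A_0=x_*W$, where $W=x^*I$. The sequence $0\to I\to\m\to\m/I\to0$ lies in $\C_{n-1}$, where $A_{n-1}$ is flat. Hence $\tau(A_{n-1})=E$. Let
\[0\to E\to A\to A_{n-1}\to0\]
be an extension whose invariant is the identity. Then $E=IA$, and $\m\otimes A=\m\otimes A_{n-1}\to A$ is a monomorphism. By Lemma \ref{localcrit}, $A$ is flat. So is $A\otimes A$, and Lemma \ref{ext} gives $\Ext^1(A\otimes A,E)=0$. Therefore the product of $A_{n-1}$ lifts to $A$. By averaging we make the lift commutative. On $E=IA$ it induces the natural $A_0$-module structure.

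The associator $a(f,g,h)=(fg)h-f(gh)$ factors through a morphism $A_0^{\otimes3}\to E$. It is a cocycle in the Hochschild complex
\[\Hom(A_0^{\otimes\bullet},x_*W)=\Hom_K(H^{\otimes\bullet},W),\]
where $H$ acts on $W$ through the counit $H\to K$. Commutativity implies that the cyclic sum of $a$ vanishes and that $a(h,g,f)=-a(f,g,h)$. By the first identity the antisymmetrization of $a$ is zero. Since $H$ is smooth, the Hochschild--Kostant--Rosenberg theorem \cite{HKR62} shows that $a=\delta c$ for some $c:A_0^{\otimes2}\to E$. By the second identity the transpose of $c$ has the same coboundary, so we may assume that $c$ is symmetric. Correcting the product by $c$ makes it associative and keeps it commutative.

Finally, $\Ext^1(\O,E)=0$, so the unit lifts to some $e:\O\to A$. Multiplication by $e$ is the identity on $E$ and on $A_{n-1}$. So it is an automorphism of $A$, and the preimage of $e$ under it is a unit.
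\end{proof}

\begin{defi}
The \emph{spectrum} $\Spec(\D)$ of a small tensor category $\D$ maps a ring $B$ to the groupoid of tensor functors $\D\to\Mod_\fp(B)$ and their isomorphisms (cf.\ \cite[Section 3.4]{Bra14}). It is a stack for the fpqc topology, because $\Mod_\fp$ is one.
\end{defi}

\begin{prop}\label{thick}
The stack $X_{\p,n}\coloneqq\Spec(\A_n)$ is algebraic with affine diagonal, and $\C_n\simeq\Q(X_{\p,n})$. It has a smooth atlas $\Spec(R_n)$, where $R_n$ is artinian local with residue field $K$ and $\m$ pulls back to its maximal ideal. These atlases are compatible with reduction modulo powers of $\m$.
\end{prop}

\begin{proof}
Let $\Gamma\coloneqq\Hom(\O,-)$ and $R_n\coloneqq\Gamma(A_n)$. Every $A_n$-module $N$ has a finite filtration by $A_0$-modules, so that $\Ext^1_{\C_n}(\O,N)=0$ by Lemma \ref{ext}. It follows that $\Gamma$ is exact and faithful on $\Mod(A_n)$. So $A_n$ is a finitely presentable projective generator, and $\Mod(R_n)\simeq\Mod(A_n)$ as tensor categories. We obtain an exact tensor functor
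\[F_n:\A_n\to\Mod_\fp(R_n),\quad M\mapsto\Gamma(A_n\otimes M).\]
It restricts to $F_j$ on $\A_j$ for $j\leq n$, and $F_0=x^*$. Hence it is faithful, $F_n(\m)$ is a finitely generated nilpotent ideal, and $R_n/F_n(\m)^{j+1}=R_j$ with $R_0=K$.

By the Barr--Beck theorem, $\C_n$ is the category of descent data for $A_n$. Thus it is the category of quasi-coherent modules on the groupoid $\Spec(H_n)\rightrightarrows\Spec(R_n)$, where $H_n\coloneqq\Gamma(A_n\otimes A_n)$. The $R_n$-algebra $H_n$ is flat because $A_n$ is flat, and its reduction is $H$. So it is smooth, and the quotient is an algebraic stack $Z$ with affine diagonal. For a quasi-compact stack $Z$ with affine diagonal, $Z(B)$ is the groupoid of cocontinuous tensor functors $\Q(Z)\to\Mod(B)$ by \cite[Theorem 1.0.3]{Ste23}. Hence $Z=\Spec(\A_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-3}]
The ring $R\coloneqq\varprojlim_nR_n$ is complete noetherian local, say with maximal ideal $\n$, and $R/\n^{n+1}=R_n$. Since $\Mod_\fp(R)=\varprojlim_n\Mod_\fp(R_n)$, the $F_n$ define a tensor functor $\Fh:\A\to\A_\p\to\Mod_\fp(R)$. Let $M'\subseteq M$. By \ref{A2}, applied to $\p^{j+1}$, the kernel of $M'/\p^{n+1}M'\to M/\p^{n+1}M$ maps to zero in $M'/\p^{j+1}M'$ for $n\gg j$. As the $F_n$ are exact, so is $\Fh$. In particular, $\Fh(\p)=\n$.

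Let $\Fh_*$ be the right adjoint of $\Fh:\C\to\Mod(R)$. Let $E_R$ be the injective hull of $K$, and write $(-)^*=\Hom_R(-,E_R)$. Then $E\coloneqq\Fh_*(E_R)$ is injective, and $\HOM(L,E)=\Fh_*((\Fh L)^*)$ for all $L\in\C$. Let $M,N\in\A$ and $Q\coloneqq(\Fh N)^*$. The isomorphism $\theta$ factors as
\[M\otimes\Fh_*(Q)\to\Fh_*(\Fh M\otimes Q)\to\Fh_*\bigl((\Fh\HOM(M,N))^*\bigr).\]
The first map becomes invertible in $\Ind(\A_\p)$. In fact, $Q$ is a directed union of $R_n$-modules, and on these $\Fh_*$ is the forgetful functor $\Mod(A_n)\to\C_n$ followed by $i_*$. So the second map becomes invertible there as well. Since $\Fh$ factors through $\A_\p$, taking $\Hom(\O,-)$ in $\Ind(\A_\p)$ undoes $\Fh_*$. We conclude that
\[\Hom_R(\Fh M,\Fh N)^*\cong\Fh M\otimes Q\to(\Fh\HOM(M,N))^*\]
is invertible. Hence so is $\Fh\HOM(M,N)\to\Hom_R(\Fh M,\Fh N)$.
\end{proof}

We call $(R,\Fh)$ the \emph{formal chart} at $\p$.

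\section{Flat tensor functors}\label{sec:flat}

Let $X\coloneqq\Spec(\A)$. For $F\in X(B)$ and an ideal $I$ we denote the image of $F(I)\to B$ by $IB$. By the universal properties, $X_{\p,n}$ is the substack of those $F$ with $\p^{n+1}B=0$ and $JB=B$ for all $J\not\subseteq\p$. For $w\in\Spec(B)$, the largest ideal $\p$ with $\p B\subseteq w$ is prime, and we say that $w$ \emph{lies over} $\p$. If $B$ is artinian local, it follows that $F$ lies in $X_{\p,n}$ for large $n$.

\begin{defi}
We say that $F\in X(B)$ is \emph{flat at $w$} if $M\mapsto F(M)_w$ is exact on $\A$. It is \emph{flat modulo $I$ at $w$} if this functor is exact on $\A/I$.
\end{defi}

\begin{lemma}\label{local}
Let $B$ be noetherian, $F\in X(B)$, and let $w$ lie over $\p$, with formal chart $(R,\Fh)$.
\begin{enumerate}[leftmargin=*]
\item There are a finite \'etale local extension $B'$ of the completion of $B_w$ and a local homomorphism $R\to B'$ with $F\otimes_BB'\cong\Fh\otimes_RB'$.
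\item For any such choice and any $I\subseteq\p$, the functor $F$ is flat modulo $I$ at $w$ if and only if $B'/IB'$ is flat over $R/IR$.
\item $F$ is flat at $w$ if it is flat modulo all $\p^n$ at $w$. The same holds if, for some $I\subseteq\p$, it is flat modulo $I$ at $w$ and $F(I)\to B$ is injective at $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. After a finite extension of its residue field, $w$ lifts along $x:\Spec(K)\to X_{\p,0}$. Let $B'$ be the corresponding extension. Since $\Spec(R_n)\to X_{\p,n}$ is smooth, the lift extends successively to the quotients of $B'$ by the powers of its maximal ideal. We pass to the limit.

2. One direction holds because $\Fh$ is exact. For the other one, apply $F$ to $\p/I\subseteq\O/I$. This gives $\Tor_1^{R/IR}(K,B'/IB')=0$, and we use the local criterion for flatness \cite[Theorem 22.3]{Mat86}.

3. By (2) and $\Fh(I)=IR$, both claims are forms of the same criterion for $R\to B'$.
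\end{proof}

\begin{prop}\label{generic}
Let $B$ be of finite type, $F\in X(B)$, and let $\q$ be a prime. There is an ideal $J\not\subseteq\q$ such that the following holds for $Z\coloneqq V(\q)\setminus V(J)$.
\begin{enumerate}[leftmargin=*]
\item The image of $G$ in $(\A/\q)_J$ is dualizable.
\item $F$ is flat modulo $\q$ at all points over $Z$.
\item Either every prime in $Z$ lies under a point of $\Spec(B)$, or none does.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r$ be the dimension of $G$ in the Tannakian category $\A_{\q,0}$. For a suitable $J$ we have $\Lambda^{r+1}G=0$ in $\A'\coloneqq(\A/\q)_J$, and $\Lambda^rG$ is invertible there. Lemma \ref{schur}(2) gives (1) and a tensor functor $\Rep(\GL_r)\to\A'$. Covering $V(\q B)\setminus V(JB)$ by finitely many affine schemes, we may assume that $F$ is defined on $\A'$.

Let $A\in\Ind(\A')$ be the image of the regular representation $\IK[\GL_r]$. This algebra is a direct sum of dualizable objects, hence flat, and $A\otimes G\cong A^r$. So $A$ generates $\Mod(A)$. Let $\Gamma\coloneqq\Hom(\O,-)$ and $S\coloneqq\Gamma(A)$. By the Gabriel--Popescu theorem, $A\otimes_S\Gamma(N)\cong N$ for every $A$-module $N$. For every point $F'\in\Spec(\A')(C)$ we get
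\begin{equation}\label{frames}
F'(A)\otimes_CF'(M)\cong F'(A)\otimes_S\Gamma(A\otimes M),
\end{equation}
naturally in $M\in\A'$. Here $F'(A)$ is the algebra of the frame bundle of $F'(G)$.

Let $0\neq s\in S$. It factors through a dualizable direct summand $D$ of $A$, and the image of $s^\vee:D^\vee\to\O$ is a non-zero ideal $J_s$. If $C$ is a field, then $s$ is non-zero in the domain $F'(A)\cong C[\GL_r]$ if and only if the prime under $F'$ does not contain $J_s$. Taking $F'$ over $\q$, we see that $S$ is a domain. By generic freeness \cite[Tag 051T]{Stacks} we can choose $s\neq0$ such that $F(A)[1/s]$ is free over $S[1/s]$. Replace $J$ by its product with a preimage of $J_s$. The image of the flat morphism $\Spec(F(A)[1/s])\to\Spec(B)$ is then the set of points over $Z$, and (2) follows from \eqref{frames}.

If there is a point over $Z$, then $F(A)[1/s]$ is faithfully flat over $S[1/s]$. Let $F'$ be a field-valued point over a prime in $Z$. Then $F'(A)\otimes_SF(A)[1/s]$ is non-zero. By \eqref{frames}, $F$ and $F'$ become isomorphic over this ring. This proves (3).
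\end{proof}

\begin{cor}\label{open}
If $B$ is of finite type and $F\in X(B)$, then the set of points at which $F$ is flat is open.
\end{cor}

\begin{proof}
This set is stable under generization. Let $w$ be one of its points, lying over $\q$. Then $F(\q)\to B$ is injective near $w$. By Proposition \ref{generic}(2) and Lemma \ref{local}(3), $F$ is flat on a neighborhood of $w$ in $\overline{\{w\}}$. The claim follows from \cite[Theorem 24.2]{Mat86}.
\end{proof}

Flatness allows us to combine infinitely many deformations.

\begin{prop}\label{products}
Let $B$ be of finite type and let $F\in X(B)$ be exact. Let $(B_i\to B)$ be a family of surjections of algebras of finite type whose kernels $I_i$ have square zero, and let $B_\infty$ be their fiber product over $B$. Then the groupoid of lifts of $F$ to $B_\infty$ is the product of the groupoids of lifts to the $B_i$.
\end{prop}

\begin{proof}
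For a lift $F_i\in X(B_i)$ the sequence
\[0\to I_i\otimes_BF(M)\to F_i(M)\to F(M)\to0\]
is exact. Indeed, this can be checked over the rings $B_i'$ given by Lemma \ref{local}(1) for $F_i$. There it follows from the flatness of $B_i'/I_iB_i'$ over $R$, which is Lemma \ref{local}(2) for $F$.

Given lifts $F_i$, let $F_\infty(M)$ be the fiber product of the $F_i(M)$ over $F(M)$, and let $I\coloneqq\prod_iI_i$ be the kernel of $B_\infty\to B$. Since $F(M)$ is finitely presented, we obtain an exact sequence
\[0\to I\otimes_BF(M)\to F_\infty(M)\to F(M)\to0,\]
whose first map is the multiplication. It shows that $F_\infty$ is right exact. It also shows that a $B_\infty$-linear map $Q\to F_\infty(M)$ which is invertible modulo $I$ is invertible: in $I\otimes F(M)\to IQ\to IF_\infty(M)$ the first map is surjective and the composition is bijective. The same holds for maps into $F_i(M)$.

Applied to $F_\infty(M)\otimes F_\infty(N)\to F_\infty(M\otimes N)$, this shows that $F_\infty$ is strong monoidal. Next, lift a finite system of generators of $F(M)$ to $F_\infty(M)$. Every relation between the generators lifts as well, after a correction by elements of $I$. So we get a map from a finitely presented module to $F_\infty(M)$ which is invertible modulo $I$. Thus $F_\infty\in X(B_\infty)$. In the same way $F_\infty\otimes B_i\to F_i$ is invertible, and any lift of $F$ to $B_\infty$ maps isomorphically to the functor built from its base changes.
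\end{proof}

\section{Algebraicity of the spectrum}\label{sec:alg}

From now on we also assume \ref{A1}. We treat $X$ and its iterated diagonals simultaneously. Fix an algebraic closure $\Kbar$. A \emph{test ring} is a finite-dimensional local $\Kbar$-algebra.

\begin{defi}
An fppf stack $Y$ with a morphism $Y\to X$ is \emph{admissible} if the following holds.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{ad-lim} $Y$ preserves directed colimits of rings.
\item\label{ad-eff} $Y(R)\simeq\varprojlim_nY(R/\n^n)$ for complete noetherian local rings $(R,\n)$.
\item\label{ad-rs} $Y(B\times_CC')\simeq Y(B)\times_{Y(C)}Y(C')$ if $B$ is of finite type and $C'\to C$ is a surjection of finite local $\IK$-algebras.
\item\label{ad-tan} The spaces of first order deformations and of infinitesimal automorphisms of every $\Kbar$-point are finite-dimensional.
\item\label{ad-prod} The conclusion of Proposition \ref{products} holds for each $y\in Y(B)$ whose image in $X(B)$ is exact.
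\item\label{ad-sm} $Y\to X$ has the lifting property for surjections of test rings.
\end{enumerate}
\end{defi}

By \ref{ad-lim}, condition \ref{ad-rs} then also holds for diagrams of test rings.

\begin{lemma}
The stack $X$ is admissible.
\end{lemma}

\begin{proof}
Condition \ref{ad-lim} follows from \ref{A1}, since $\Mod_\fp$ preserves directed colimits. Condition \ref{ad-eff} holds because it holds for $\Mod_\fp$. Condition \ref{ad-prod} is Proposition \ref{products}, and \ref{ad-sm} is trivial. A $\Kbar$-point is defined over a finite extension of $\IK$. If it lies over $\p$, then the fields $k$ and $K$ of Proposition \ref{residue} are finite over $\IK$, so the stacks $X_{\p,n}$ are of finite type. This gives \ref{ad-tan}.

If $B$ is artinian local, then \ref{ad-rs} holds because the $X_{\p,n}$ are algebraic \cite[Tag 07WQ]{Stacks}. In general, let $\widehat B$ be the completion of $B$ at the closed point $w$ determined by $B\to C$. By passing to the limit we get \ref{ad-rs} for $\widehat B$. The completion of $B\times_CC'$ is $\widehat B\times_CC'$, and $B\times_CC'\to B$ is an isomorphism away from $w$. Formal gluing of coherent modules \cite[Theorem 2.6]{Art70}, applied to both rings, therefore gives
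\[X(B\times_CC')\simeq X(B)\times_{X(\widehat B)}X(\widehat B\times_CC')\simeq X(B)\times_{X(C)}X(C').\qedhere\]
\end{proof}

Let $Y$ be admissible and let $W=\Spec(B)$ be of finite type. We call $W\to Y$ \emph{versal} at a closed point $w$ if it has the lifting property for all surjections $C'\to C$ of test rings and all morphisms $\Spec(C)\to W$ with image $w$.

\begin{lemma}\label{approx}
Let $W\to Y$ be versal at $w$. Let $T\to Y$ be a morphism from an affine scheme of finite type, and let $T_0\subseteq T$ be a closed subscheme. A $Y$-morphism $T_0\to W$ which maps a closed point $t$ to $w$ extends to a $Y$-morphism on an \'etale neighborhood of $t$ in $T$.
\end{lemma}

\begin{proof}
Let $(D,\n)$ be the complete local ring of $T_{\Kbar}$ at a point over $t$. Put $D_m\coloneqq D/\n^m$, and let $\bar D_m$ be its quotient by the ideal of $T_0$. By \ref{ad-rs}, an extension over $D_m$ glues with the given morphism to an extension over $D_m\times_{\bar D_m}\bar D_{m+1}$. This ring is a quotient of $D_{m+1}$, so versality gives an extension over $D_{m+1}$. By \ref{ad-eff} we get an extension over $D$. By \ref{ad-lim} the functor of extensions preserves directed colimits. Artin approximation \cite[Theorem 1.12]{Art69} gives an extension on an \'etale neighborhood in $T_{\Kbar}$, and it is defined over a finite extension of $\IK$.
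\end{proof}

\begin{prop}\label{versal-open}
If $y:W\to Y$ is versal at $w$, then it is versal at all closed points of a neighborhood of $w$, and its image $F$ in $X$ is exact on such a neighborhood.
\end{prop}

\begin{proof}
Let $w$ lie over $\p$. By \ref{ad-sm}, $W\to X$ is versal at $w$. So the morphisms $\Spec(B_w/\p^{n+1}B_w)\to X_{\p,n}$, which are essentially of finite type, satisfy the infinitesimal criterion for smoothness and are flat. By Lemma \ref{local}(3), $F$ is flat at $w$. By Corollary \ref{open} we may shrink $W$ so that $F$ is exact.

Let $(w_i)$ be the family of all closed points at which $y$ is not versal. For each $i$ choose a lifting problem at $w_i$ which has no solution and whose kernel has square zero. By \ref{ad-lim} it is defined over a finite extension of $\IK$, say by $B\to C_i\leftarrow C_i'$ and a lift of $y|_{C_i}$ to $C_i'$. By \ref{ad-rs} we get lifts of $y$ to the rings $B_i\coloneqq B\times_{C_i}C_i'$. By \ref{ad-prod} they come from one lift to $B_\infty$. By \ref{ad-lim} this lift comes from a lift to a subalgebra $B''\subseteq B_\infty$ of finite type which maps onto $B$.

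Apply Lemma \ref{approx} to $T=\Spec(B'')$ and the identity of $T_0=W$. We get an extension $T'\to W$ on an \'etale neighborhood $T'$ of $w$. Suppose that $w_i$ lies in the image of $T'$. Test rings are strictly henselian, so the morphism from the $i$-th test ring $\Spec(C_i'\otimes\Kbar)\to T$ lifts to $T'$; here the tensor product is taken over the field of definition. Its composition with $T'\to W$ solves the $i$-th lifting problem, a contradiction. Hence the image of $T'$ is the desired neighborhood.
\end{proof}

\begin{thm}\label{algebraic}
Every admissible stack $Y$ is algebraic and locally of finite type. It has a smooth covering by affine schemes $W_\alpha$ whose morphisms to $X$ are exact tensor functors.
\end{thm}

\begin{proof}
By \ref{ad-rs} and \ref{ad-tan}, every $\Kbar$-point of $Y$ has a versal formal deformation \cite[Tag 06IW]{Stacks}. It is effective by \ref{ad-eff}. By \ref{ad-lim} and Artin's algebraization theorem \cite[Tag 07XH]{Stacks} it comes from an affine scheme of finite type over $\Kbar$ with a morphism to $Y$ which is versal at a closed point. This morphism is defined over a finite extension of $\IK$. Using Proposition \ref{versal-open}, we obtain affine schemes $W_\alpha$ of finite type and morphisms $W_\alpha\to Y$ which are versal at all closed points, induce exact tensor functors, and together hit every $\Kbar$-point. By \ref{ad-lim} and Lemma \ref{approx}, with $T_0$ a point, $\coprod_\alpha W_\alpha\to Y$ is an epimorphism of stacks.

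The sheaves $Y_{\alpha\beta}\coloneqq W_\alpha\times_YW_\beta$ are admissible. Indeed, \ref{ad-lim}--\ref{ad-prod} hold for affine schemes of finite type and pass to fiber products, and \ref{ad-sm} follows from versality. If all $Y_{\alpha\beta}$ are algebraic spaces, then they are smooth over $W_\alpha$ and $W_\beta$ by the infinitesimal criterion. In this case $Y$ is the quotient of a smooth groupoid, and the theorem holds for $Y$.

We use this three times. If $Y$ is a subsheaf of an affine scheme $Z$, then $Y_{\alpha\beta}=W_\alpha\times_ZW_\beta$ is a scheme. If $Y$ is a sheaf of sets, then $Y_{\alpha\beta}$ is a subsheaf of $W_\alpha\times W_\beta$, so it is an algebraic space by the first case. In general $Y_{\alpha\beta}$ is a sheaf of sets, so it is an algebraic space by the second case.
\end{proof}

\begin{cor}\label{finitetype}
The stack $X$ is algebraic of finite type and has affine stabilizers. Its points correspond bijectively to the primes of $\A$.
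\end{cor}

\begin{proof}
The field-valued points over $\p$ are those of the gerbe $X_{\p,0}$. This proves the claims about points and stabilizers. By Proposition \ref{generic}(3), if the image of $W_\alpha$ contains a prime $\q$, then it contains a non-empty open subset of $V(\q)$. By noetherian induction, finitely many $W_\alpha$ cover $X$.

By Proposition \ref{generic}(1) and noetherian induction, $X$ is also covered by finitely many locally closed substacks $\Spec(\A')$ such that $G$ is dualizable in $\A'$. The tensor powers of $G$ are dense in $\Ind(\A')$ by the Gabriel--Popescu theorem. So an isomorphism between two points $F,F'$ of $\Spec(\A')$ is an isomorphism of vector bundles $F(G)\to F'(G)$ whose tensor powers commute with all morphisms $G^{\otimes m}\to G^{\otimes n}$. This is a closed condition, and hence $\Spec(\A')$ has affine diagonal. Thus $X$ receives a quasi-compact surjection from a quasi-separated stack, and so it is quasi-separated.
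\end{proof}

\section{Recognition of algebraic stacks}\label{sec:rec}

It remains to study the tautological tensor functor $\Psi:\A\to\Coh(X)$, $M\mapsto(F(M))_{F\in X(B)}$. We extend it to $\Psi:\C\to\Q(X)$ and denote its right adjoint by $\Psi_*$. By Theorem \ref{algebraic}, $\Psi$ is exact. Since $\Psi$ preserves finitely presentable objects, $\Psi_*$ preserves filtered colimits. For the inclusion $\iota:X_{\p,n}\to X$ we have $\iota^*\Psi=i^*$ under the equivalence of Proposition \ref{thick}, and hence $\Psi_*\iota_*=i_*$.

\begin{lemma}\label{basechange}
The counit $\Psi i_*=\Psi\Psi_*\iota_*\to\iota_*$ is an isomorphism.
\end{lemma}

\begin{proof}
First, $\Psi\HOM(M,N)\to\HOM(\Psi M,\Psi N)$ is invertible for $M\in\A$ and $N\in\C$. Indeed, we may assume $N\in\A$ and check this over the rings $B'$ which Lemma \ref{local} attaches to the points of the $W_\alpha$. These are flat over the formal charts, so Theorem \ref{intro-3} applies.

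Every object of $\C_n$ has the form $i^*M$, where $M\in\C$ is killed by $\p^{n+1}$. By \eqref{deligne} we have
\[i_*i^*M={\varinjlim}_{J\not\subseteq\p}\,{\varinjlim}_m\HOM(J^{\otimes m},M).\]
By Deligne's formula, $\Psi$ maps this object to $\varinjlim_Jj_*j^*\Psi M$, where $j$ is the inclusion of the open substack $X_{\Psi(J)}$.

Let $Z\subseteq X$ be the closed substack defined by $\Psi(\p^{n+1})$. Then $X_{\p,n}$ is the intersection of the open substacks $Z\cap X_{\Psi(J)}$. So its only point $z$ is a generic point of $Z$. These open substacks are cofinal among the neighborhoods of $z$ in $Z$, by Proposition \ref{generic}(3) applied to atlases of open substacks of $X$. Near $z$, the reduction of $Z$ is a gerbe over an integral affine scheme \cite[Tag 06RC]{Stacks}. Hence there is a cofinal system of neighborhoods with affine transition maps. It follows that $\varinjlim_Jj_*j^*\Psi M=\iota_*\iota^*\Psi M$, as required.
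\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-1}]
The conditions are necessary by Proposition \ref{necessary}. Assume that they hold. By Lemma \ref{fp-gen}, $\A$ has a tensor generator, so the previous sections apply. By Lemma \ref{basechange} the counit of $\Psi\dashv\Psi_*$ is invertible on all objects $\iota_*Q$. By the triangle identity the unit is invertible on all objects $i_*Q$. Both functors are left exact and preserve filtered colimits. So $\Psi$ is an equivalence once we know that unit and counit are invertible on injective objects.

For the counit we use Remark \ref{inj-stack}. Each $p_*E_w$ is a directed union of direct images from artinian local rings, and these have the form $\iota_*Q$.

For the unit it suffices to consider an indecomposable injective $E\in\C$. Any two non-zero subobjects of $E$ meet. Let $\p$ be maximal among the annihilators of non-zero subobjects of $E$. It is prime, and $E[J]=0$ for $J\not\subseteq\p$, since otherwise $E[J]\cap E[\p]$ would be non-zero and killed by $J+\p$. Being injective, $E$ therefore lies in all the reflective subcategories $\C_J$ with $J\not\subseteq\p$. So does $E[\p^{n+1}]$, which thus has the form $i_*Q$. If $M\subseteq E$ is noetherian, then \ref{A2} gives $M[\p]\cap\p^nM=0$ for some $n$, and hence $\p^nM=0$. So $E$ is the directed union of the $E[\p^{n+1}]$.

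We conclude that $\A\simeq\Coh(X)$. By Corollary \ref{finitetype} and Proposition \ref{gen-qaff}, $X$ is of finite type with quasi-affine diagonal. Any other such stack with the same tensor category is equivalent to $X$ by \cite[Theorem 1.1]{HR19}.
\end{proof}

\begin{rem}
In particular, \ref{A1}--\ref{A4} imply that $\A$ has an exact faithful tensor functor to the modules over an algebra of finite type. The stabilizers of $X$ are the Tannaka groups of the residue categories $\A_{\p,0}$. So one can also read off from $\A$ whether $X$ is a Deligne--Mumford stack or an algebraic space.
\end{rem}

We end with some categories which the conditions exclude.

\begin{ex}
The category $\Mod_\fp(\IK[[t]])$ satisfies all conditions except \ref{A1}. Finite-dimensional super vector spaces satisfy all except \ref{A4}. Finite-dimensional $\mathbb{N}$-graded vector spaces satisfy all except \ref{A3}; here and below the symmetry carries no signs.

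The morphism $\theta$ sees more than the residue categories. Let $\A$ consist of those finitely generated $\mathbb{Z}/2$-graded modules over $\IK[\varepsilon]/\varepsilon^2$, with $\varepsilon$ even, whose odd part is killed by $\varepsilon$. This is an abelian tensor category with an exact faithful tensor functor to a module category, and its only residue category is $\Rep(\mu_2)$. The simple odd object $E$ is injective. For $M=\O/\varepsilon$ and $N=\O$, the morphism $\theta$ is multiplication by $\varepsilon$ on $E$, which is zero. So $\A$ is not one of the categories $\Coh(X)$ of Theorem \ref{intro-1}.
\end{ex}

\end{document}
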